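# List edge colouring and linear arboricity with polylogarithmic error

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every graph of maximum degree $\Delta$ has list chromatic index at most $\Delta+O(\log^6\Delta)$ and linear arboricity at most $\Delta/2+O(\log^6\Delta)$. For both problems, the previous error terms depending only on $\Delta$ were at least a fixed power of $\Delta$. The first bound also holds for online list colouring and for the Alon–Tarsi number of the line graph. Both results follow from one decomposition theorem.

## 1. Introduction

Graphs are finite and simple, and $\Delta$ denotes the maximum degree.

The **List Edge Colouring Conjecture** asserts that the list chromatic index $\chi'_\ell(G)$ equals the chromatic index, and so is at most $\Delta+1$. Galvin [8] proved it for bipartite graphs. For general graphs, the known bounds on $\chi'_\ell(G)-\Delta$ are:

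- $o(\Delta)$, by Kahn [11];
- $O(\Delta^{2/3}\sqrt{\log\Delta})$, by Häggkvist and Janssen [9];
- $O(\Delta^{1/2}\log^4\Delta)$, by Molloy and Reed [16];
- $\Delta^{2/5}(\log\Delta)^{O(1)}$, announced by Molloy [15].

The linear arboricity $\operatorname{la}(G)$ is the least number of linear forests (vertex-disjoint unions of paths) that partition $E(G)$. The **Linear Arboricity Conjecture** of Akiyama, Exoo and Harary [1] asserts that $\operatorname{la}(G)\le\lceil(\Delta+1)/2\rceil$. Alon [2] proved it asymptotically. After improvements in [3, 7], Lang and Postle [13] obtained $\Delta/2+O(\Delta^{1/2}\log^4\Delta)$. Christoph, Draganić, Girão, Hurley, Michel and Müyesser [6] proved the bound $\Delta/2+O(\log n)$ for $n$-vertex graphs. In terms of $\Delta$ alone, the Lang–Postle bound remained the best known.

We make both error terms polylogarithmic in $\Delta$, with no dependence on $n$.

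**Theorem 1.** *Every graph $G$ of maximum degree $\Delta\ge2$ satisfies*
$$\chi'_\ell(G)\le\Delta+O(\log^6\Delta).$$
*The same bound holds for the Alon–Tarsi number of the line graph of $G$.*

**Theorem 2.** *Every graph $G$ of maximum degree $\Delta\ge2$ satisfies*
$$\operatorname{la}(G)\le\Delta/2+O(\log^6\Delta).$$

The *Alon–Tarsi number* of a graph $H$ is the least $m$ such that $\prod_{uv\in E(H)}(x_u-x_v)$ has a monomial with nonzero coefficient and all exponents less than $m$. It is an upper bound on the list chromatic number [4] and on its online version [19].

The list total chromatic number is at most $\chi'_\ell(G)+2$. So Theorem 1 also shows that it exceeds the total chromatic number by $O(\log^6\Delta)$. Noel [17] recently showed that these two parameters can differ.

### The decomposition theorem

Let $q$ be a positive multiple of $4$. A **block of length $q/2$** in $G$ consists of

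- a partition $V(G)=U\cup W$,
- a labelling $a:V(G)\to\{0,\dots,q-1\}$, and
- possibly empty matchings $M_0,\dots,M_{q/2-1}$ of $G$ between $U$ and $W$,

such that
$$a(u)+a(w)\equiv 2j\ \text{ or }\ 2j+1\pmod q\qquad\text{for every }uw\in M_j .$$

**Theorem 3.** *The edges of every graph of maximum degree $\Delta\ge2$ can be partitioned into $O(\log^6\Delta)$ blocks of total length at most $\Delta+O(\log^6\Delta)$.*

Section 2 shows that in both colouring problems each block costs only a constant number of extra colours. The main work is to find long blocks whose matchings are almost perfect. Independent random labels are too uneven for this, because they have square-root fluctuations. We instead choose the labels by repeated balanced halving, so that they sample accurately every set with a short local description. We then show that any obstruction to Hall's condition is close to such a set.

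**Credit for ideas.** The algebraic argument develops the circulant construction and the blocked out-degrees of Janssen [10] and Häggkvist and Janssen [9]. Vertex partitions were used for linear arboricity in [3, 7]. Halving along a pairing with few crossings comes from discrepancy theory [14]. Describing sets by small samples is in the spirit of Sapozhenko [18], and preserving all cuts under sampling goes back to Karger [12]. We apply the Local Lemma to connected sets of all sizes, as Bilu and Linial [5] do.

**Standard tools.** We use Hall's theorem, Chernoff bounds, the general Lovász Local Lemma [3], and the following facts. For the second and third, see [20].

- *McDiarmid's inequality.* If $Z$ is a function of independent variables, and changing the $i$th changes $Z$ by at most $c_i$, then $\Pr(|Z-\mathbb EZ|>t)\le2\exp(-2t^2/\sum c_i^2)$.
- *The Mendelsohn–Dulmage theorem.* If a bipartite graph with parts $U,W$ has a matching covering $U'\subseteq U$ and a matching covering $W'\subseteq W$, then it has a matching covering $U'\cup W'$.
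- *The bipartite factor theorem.* Let $0\le r'\le r$ be integers. A bipartite graph with parts $U,W$ has a spanning subgraph with all degrees in $[r',r]$ if, for all $S\subseteq U$ and $T\subseteq W$,
$$r'|S|\le r|T|+e(S,W\setminus T)\quad\text{and}\quad r'|T|\le r|S|+e(T,U\setminus S).$$
- Every graph of maximum degree at most $k$ is a subgraph of a $k$-regular graph, which can be taken bipartite if the original graph is.

Throughout, $k$ is sufficiently large and $L=\log k$. We write $f(S)=\sum_{v\in S}f(v)$ and $z_\pm=\max(\pm z,0)$.

## 2. From blocks to colourings

Theorems 1 and 2 follow from Theorem 3 and the next lemma.

**Lemma 4.** *Suppose $E(G)$ is partitioned into $s$ blocks of total length $\ell$. Then*

(a) *the line graph of $G$ has Alon–Tarsi number at most $\ell+2s$;*

(b) $\operatorname{la}(G)\le\ell/2+2s$.

*Proof of (a).* List the matchings as $N_0,\dots,N_{\ell-1}$, block by block and in order within each block. For an edge $e=uv$ in the $b$th block, use the labels and modulus of that block to write
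$$a(u)+a(v)=q\kappa(e)+\omega(e),\qquad \kappa(e)\in\{0,1\},\quad 0\le\omega(e)<q.$$
Put $\rho(e)=\ell+2(s-b)+\kappa(e)$. We claim:

> $(*)$ If $e=uv\in N_i$ and $e'=uv'\in N_{i'}$ with $i<i'$, then $\rho(e')\le\rho(e)$. If equality holds, then $e,e'$ are in the same block and $a(v')>a(v)$.

For different blocks the inequality is strict. Within a block, $\omega(e)<\omega(e')$, and an edge at $u$ has $\kappa=1$ exactly when $\omega<a(u)$. Hence $\kappa(e')\le\kappa(e)$, and equality gives $a(v')>a(v)$. This proves $(*)$.

Using the bipartition of its block, orient $N_i$ from $U$ to $W$ if $i$ is even, and from $W$ to $U$ if $i$ is odd. Give an edge $e\in N_i$ with tail $u$ and head $v$ the *ranks*
$$\pi_v(e)=\lfloor i/2\rfloor,\qquad \pi_u(e)=\rho(e)-\lfloor i/2\rfloor .$$
Head ranks are less than $\ell/2$, and tail ranks are greater than $\ell/2$. Since blocks have even length, each vertex is the head of at most one edge of $N_{2m}\cup N_{2m+1}$, and the tail of at most one. By $(*)$, the ranks at each vertex $v$ are therefore distinct. Let $S_v$ be the set of these ranks, and let $E(v)$ be the set of edges at $v$.

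We show that $(\pi_v)$ is the *only* system of bijections $\pi'_v:E(v)\to S_v$ satisfying $\pi'_u(e)+\pi'_v(e)=\rho(e)$ for all $e=uv$. Order the edges by increasing $i$, and within $N_i$ by decreasing label of the head. Suppose $\pi'$ agrees with $\pi$ on all edges before $e\in N_i$. Let $e$ have tail $u$ and head $v$, and put $m=\lfloor i/2\rfloor$. At every vertex, all ranks smaller than $m$ are taken by earlier edges.

Let $e'=uv'$ be the edge with $\pi'_u(e')=\rho(e)-m$, and suppose $e'\ne e$. Then $e'$ lies in a later matching than $e$, so
$$m\le\pi'_{v'}(e')=m+\rho(e')-\rho(e).$$
By $(*)$, the edge $e'$ lies in the same block as $e$, with $a(v')>a(v)$ and $\pi'_{v'}(e')=m$. Now $m\in S_{v'}$, and $v'$ is on the same side of the block as $v$. So $v'$ is the head of an edge of $N_i$. That edge precedes $e$ and already has rank $m$ at $v'$, a contradiction. Thus $e'=e$, and uniqueness follows by induction.

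Consequently, $\prod_e x_e^{\rho(e)}$ has coefficient $\pm1$ in
$$\prod_{v\in V(G)}\det\big(x_e^{\,t}\big)_{e\in E(v),\ t\in S_v}.$$
Each determinant is divisible by the Vandermonde product in its variables. The product of these Vandermonde products is, up to sign, the graph polynomial of the line graph. That polynomial therefore has a nonzero monomial dividing $\prod_e x_e^{\rho(e)}$. Since $\rho(e)\le\ell+2s-1$, part (a) follows.

*Proof of (b).* Fix a block and $0\le i<q/4$. Traverse a cycle of $M_{2i}\cup M_{2i+1}$, leaving each vertex of $U$ along $M_{2i}$. The labels of successive vertices of $U$ increase by $1$, $2$ or $3$ modulo $q$. So the cycle contains some $u\in U$ with $a(u)\in\{2i,2i+1,2i+2\}$. Deleting the edge of $M_{2i}$ at every vertex of $U$ with such a label leaves a linear forest.

The other end of a deleted edge has label in $\{2i-2,\dots,2i+1\}$ modulo $q$. As $i$ varies, each vertex therefore meets at most two deleted edges. These edges form a bipartite graph, so they split into two matchings. The block thus splits into $q/4+2$ linear forests. ∎

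Theorem 3 rests on two propositions, proved in Sections 4 and 5.

**Proposition 5.** *Every $k$-regular graph has a spanning bipartite subgraph with all degrees in $[r-K,r]$, where $r=\lfloor k/4\rfloor$ and $K=O(L^3)$.*

**Proposition 6.** *There is an absolute constant $C_0$ with the following property. Let $G$ be $k$-regular and bipartite, and let $q\ge4$ be a power of two with $k/q\ge C_0L^5$. Then $G$ has a block of length $q/2$ in which each $M_j$ covers every vertex whose label is not $j$.*

*Proof of Theorem 3.* Suppose $G$ has maximum degree at most $k$. Apply Proposition 5 to a $k$-regular supergraph. This splits $G$ into a bipartite graph $B$ of maximum degree at most $r$ and a graph of maximum degree at most $k-r+K$.

We remove blocks from $B$ one at a time. Suppose that what remains of $B$ has maximum degree at most $r_i\ge r/2$, where $r_0=r$. Embed it in an $r_i$-regular bipartite graph and apply Proposition 6 with the largest admissible power of two, $q_i=\Theta(k/L^5)$. Each vertex is missed by at most one matching of the resulting block. So deleting its restriction to what remains of $B$ leaves maximum degree at most
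$$r_{i+1}=r_i-q_i/2+1.$$
After $t=O(L^5)$ steps we reach $r_t<r/2$. What remains of $G$ then has maximum degree at most $k'=k-r+K+r_t\le0.9k$. The total length of the removed blocks is
$$r-r_t+t=k-k'+O(L^5).$$

Start with $k=\Delta$ and repeat. After $O(\log\Delta)$ repetitions, the maximum degree is bounded by an absolute constant. The remaining edges split into $O(1)$ matchings. Each of these is a block of length $2$, with all labels zero and $M_1$ empty. Summing the lengths proves the theorem. ∎

## 3. Balanced sampling

Fix a constant $c$ and a $k$-regular graph $G$. In this section, implicit constants depend only on $c$. In all applications, $c$ is an absolute constant.

A **mark** is a vertex of $G$ together with a symbol from a fixed alphabet of size at most $k^c$. A **code** is a set of marks. A **local rule** assigns to each code $F$ a vector-valued function $\Phi_F$ on $V(G)$ such that

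- $\Phi_\varnothing=0$, and
- for each $v$, the value $\Phi_F(v)$ depends only on the marks of $F$ within distance $c$ of $v$.

We regard a function on $V(G)\times I$, for any set $I$, as a vector-valued function on $V(G)$. Functions on subsets are extended by zero. A **local family** is a collection of at most $k^c$ local rules.

Link two marks if their vertices are at distance at most $2c+1$. This defines *connected* codes and the *components* $F_1,F_2,\dots$ of a code $F$. We have $\Phi_F=\sum_i\Phi_{F_i}$. The summands have disjoint supports, with no edge of $G$ between different supports.

**Lemma 7.** *Fix $b\ge1$. Consider finitely many bad events, determined by independent variables, each with a positive integer size. Suppose that*

- *an event of size $m$ involves at most $k^bm$ variables and has probability at most $k^{-(2b+2)m}$;*
- *each variable is involved in at most $k^{bm}$ events of size $m$.*

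*Then with positive probability no bad event occurs.*

*Proof.* Give an event of size $m$ the weight $x=(ek^{-2b-2})^m$. The events involving a given variable have total weight at most $\sum_{m\ge1}(ek^{-b-2})^m\le k^{-b}/2$. So the product of $1-x$ over the events sharing a variable with a given event of size $m$ is at least $e^{-m}$. The Local Lemma applies. ∎

A graph of maximum degree $M$ has at most $(eM)^m$ connected $m$-sets containing a given vertex. Hence Lemma 7 applies in the following situation.

- Each variable is attached to one or two vertices, with at most $k$ variables at each vertex.
- The events are indexed by a rule from a local family and a nonempty connected code $F$.
- Each event involves only variables attached within bounded distance of $F$.
- Each event has probability at most $k^{-C|F|}$, for a sufficiently large constant $C$.

**Lemma 8 (halving).** *Let $U\subseteq V(G)$ be partitioned into classes, and let $Q(u)$ be the class of $u$. Let $d>0$, and suppose $|N(w)\cap Q(u)|\ge d/2$ whenever $u\in U$ and $w\in N(u)$. Let $0<\varepsilon<1$.*

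*Take a local family whose rules produce numbers $g_F(u)\in[-1,1]$ for $u\in U$, and $h_F(w,Q)\in\mathbb R$ for vertices $w$ and classes $Q$. Put*
$$\Omega_F=\sum_{u\in U}\Big(\frac1k\sum_{w\in N(u)}|g_F(u)-h_F(w,Q(u))|+\frac{|g_F(u)|}{d}\Big).$$

(a) *There is $\sigma:U\to\{\pm1\}$ such that, for every rule and code,*
$$\Big|\sum_{u\in U}\sigma(u)g_F(u)\Big|\le\varepsilon\,\Omega_F+O(L^2|F|/\varepsilon).$$

(b) *Suppose also that $U=V(G)$, and that a second local family produces the indicator functions of vertex sets $S_F,T_F$. Let $J_F$ be the set of ordered pairs $(u,v)$ of adjacent vertices with $u\in S_F$ and $v\notin T_F$. Then $\sigma$ can also be chosen so that, for every rule, code and sign $\theta$,*
$$\Big|\,\big|\{(u,v)\in J_F:\sigma(u)=\theta,\ \sigma(v)=-\theta\}\big|-\tfrac14|J_F|\,\Big|\le\varepsilon|J_F|+|S_F|+O(kL|F|/\varepsilon).$$

*Proof.* Both right-hand sides are additive over the components of $F$, as are the expressions inside the absolute values on the left. So it suffices to treat nonempty connected codes.

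*Step 1: an auxiliary multigraph.* Each $u\in U$ makes $\nu=\lceil C'L\rceil$ independent picks, where $C'$ is a large constant. In each pick it chooses $w\in N(u)$ uniformly, then chooses $u'\in N(w)\cap Q(u)$ uniformly, and adds the edge $uu'$ to a multigraph $\Pi$ on $U$. Let
$$Z_F=\sum_{uu'\in E(\Pi)}|g_F(u)-g_F(u')|.$$
The triangle inequality through $h_F(w,Q(u))$ gives $\mathbb EZ_F\le2\nu\Omega_F$. The summands are independent and lie in $[0,2]$, so $\mathbb Ee^{Z_F/2}\le e^{\mathbb EZ_F}$. Therefore
$$Z_F=O(L\Omega_F+L|F|)\tag{1}$$
except with probability $k^{-C|F|}$.

We add one more type of bad event. Let $S$ be a subset of a class that is connected in the square of $G$ and has $|S|\le d/4$. The event that all picks from $S$ land in $S$ has probability at most $2^{-\nu|S|}$. Give it size $|S|$.

By Lemma 7, we can fix $\Pi$ so that (1) holds for all rules and connected codes, and every component of $\Pi$ has more than $d/4$ vertices.

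*Step 2: a pairing.* Take a spanning tree of each component of $\Pi$. Pair all but at most one of its vertices so that the tree paths joining the pairs are edge-disjoint. A pairing of minimum total path length has this property.

At an unpaired vertex, $|g_F|$ is at most its average over the component plus the sum of $|g_F(u)-g_F(u')|$ over the tree edges. Hence
$$P_F:=\sum_{\text{pairs }uu'}|g_F(u)-g_F(u')|+\sum_{\text{unpaired }u}|g_F(u)|\le2Z_F+\frac4d\sum_u|g_F(u)|.$$
By (1), $P_F=O(L\Omega_F+L|F|)$.

*Step 3: signs.* Independently give each pair random opposite signs, and each unpaired vertex a random sign. By McDiarmid's inequality, except with probability $k^{-C|F|}$,
$$\Big|\sum_u\sigma(u)g_F(u)\Big|=O\big(\sqrt{P_FL|F|}\big)\le\varepsilon\Omega_F+O(L^2|F|/\varepsilon).$$

In (b), at most $|S_F|$ elements of $J_F$ consist of two paired vertices. So the count has expectation within $|S_F|$ of $|J_F|/4$. Its bounded-difference constants satisfy $c_i\le4k$ and $\sum c_i\le2|J_F|$. Except with probability $k^{-C|F|}$, its deviation is therefore
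$$O\big(\sqrt{k|J_F|L|F|}\big)\le\varepsilon|J_F|+O(kL|F|/\varepsilon).$$
A second application of Lemma 7 completes the proof. ∎

Now let $G$ be bipartite with parts $U,W$. For $\varphi:V(G)\times\mathbb Z_q\to\mathbb R$ and $u\in U$, define
$$\mu(\varphi)=\frac1q\sum_{u\in U}\sum_{t\in\mathbb Z_q}\varphi(u,t),$$
$$\nabla\varphi(u,t)=\frac1k\sum_{w\in N(u)}|\varphi(u,t)-\varphi(w,t)|+|\varphi(u,t+1)-\varphi(u,t)|.$$

**Lemma 9 (sampling).** *Fix $0<\eta<1/10$, and let $k$ be large in terms of $\eta$ and $c$. Let $q\ge2$ be a power of two with $D:=k/q\ge L^5$. Take a local family producing functions $\varphi_F:V(G)\times\mathbb Z_q\to[-1,1]$. Then there is $a:U\to\mathbb Z_q$ such that*

(a) *every $w\in W$ has $(1\pm\eta)D$ neighbours of each label;*

(b) *for every rule and code,*
$$\Big|\sum_{u\in U}\varphi_F(u,a(u))-\mu(\varphi_F)\Big|\le\eta\,\mu(\nabla\varphi_F)+O(L^4|F|/\eta).$$

If $\varphi_F$ is nonnegative and vanishes on $W\times\mathbb Z_q$, then $\mu(\nabla\varphi_F)\le3\mu(\varphi_F)$. In that case (b) gives relative error $3\eta$, plus the additive term.

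*Proof.* We use two kinds of auxiliary rules, with values $\chi_F(u,t)\in[0,1]$.

- For each given rule, take $\chi_F=\nabla\varphi_F/4$.
- For each dyadic interval $I\subseteq\{0,\dots,q-1\}$, let $\chi_F(u,t)$ indicate that $t\in I$ and $u$ is adjacent to a marked vertex.

Put $i_0=\log_2q\le2L$ and $\varepsilon=\eta/(8i_0)$. We choose the binary digits of the labels in turn, starting with the most significant. After $i$ steps, each $u$ has a dyadic interval $I_i(u)$ of length $q/2^i$. Vertices with the same interval form a class. Put $d_i=k/2^i$ and
$$Z_i(\varphi)=\sum_{u\in U}\frac1{|I_i(u)|}\sum_{t\in I_i(u)}\varphi(u,t).$$
Thus $Z_0=\mu$, and $Z_{i_0}(\varphi)=\sum_u\varphi(u,a(u))$.

Suppose every $w\in W$ has $(1\pm\eta)d_i$ neighbours in each of the $2^i$ classes, as holds for $i=0$. For an interval $I$ with lower half $I'$ and upper half $I''$, put
$$\delta_I\varphi(v)=\frac1{|I|}\Big(\sum_{t\in I'}\varphi(v,t)-\sum_{t\in I''}\varphi(v,t)\Big).$$
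Apply Lemma 8(a) with $d=d_i$ to the following rules, identifying classes with their intervals.

- For each given rule, take $g(u)=\delta_{I_i(u)}\varphi_F(u)$ and $h(w,I)=\delta_I\varphi_F(w)$.
- For each auxiliary rule, take $g(u)=\delta_{I_i(u)}\chi_F(u)$ and $h=0$.

Give $u$ the lower half of its interval if $\sigma(u)=1$, and the upper half otherwise. In both cases $Z_{i+1}-Z_i=\sum_u\sigma(u)g(u)$.

For a given rule, $|g(u)|\le\sum_{t\in I_i(u)}|\varphi_F(u,t+1)-\varphi_F(u,t)|$. Since $|I_i(u)|\le d_i$, this and the triangle inequality give $\Omega_F\le Z_i(\nabla\varphi_F)$. For an auxiliary rule, $\Omega_F\le2Z_i(\chi_F)$. Hence
$$|Z_{i+1}(\varphi_F)-Z_i(\varphi_F)|\le\varepsilon Z_i(\nabla\varphi_F)+O(L^3|F|/\eta),\tag{2}$$
$$|Z_{i+1}(\chi_F)-Z_i(\chi_F)|\le2\varepsilon Z_i(\chi_F)+O(L^3|F|/\eta).\tag{3}$$
We have $(1+2\varepsilon)^{i_0}\le1+\eta/2$. So (3), applied to the steps taken so far, yields
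$$|Z_{i+1}(\chi_F)-\mu(\chi_F)|\le\tfrac\eta2\mu(\chi_F)+O(L^4|F|/\eta).\tag{4}$$

Apply (4) to the second kind of auxiliary rule, with a single mark at $w$. It shows that $w$ has $(1\pm\eta/2)d_{i+1}+O(L^4/\eta)$ neighbours in each new class. Since $d_{i+1}\ge L^5$, this is $(1\pm\eta)d_{i+1}$. So the process continues, and (a) holds at the end.

Finally, (4) gives $Z_i(\nabla\varphi_F)\le2\mu(\nabla\varphi_F)+O(L^4|F|/\eta)$ for every $i$. Substituting this in (2) and summing over $i$ proves (b). ∎

## 4. Proof of Proposition 5

Let $\varepsilon$ be a small absolute constant. Implicit constants do not depend on $\varepsilon$ until we fix it at the end. Put $p=C_1L/k$, where $C_1$ is a large absolute constant.

**Choosing the bipartition.** Use four symbols, so that a code $F$ specifies four vertex sets $S_0,T_0,S_1,T_1$. Define
$$\hat S=\{v:|N(v)\cap T_0|\ge pk/4\}\,\triangle\,S_1,\qquad \hat T=\{v:|N(v)\cap S_0|\ge pk/4\}\,\triangle\,T_1.$$
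Apply Lemma 8 with the single class $V(G)$ and $d=k$. In part (a), take $(g,h)$ to be each of
$$(1_{\hat S},1_{\hat T}),\qquad(1_{\hat T},1_{\hat S}),\qquad(1_{N(S_0)},0).$$
In part (b), take $(\hat S,\hat T)$ and $(\hat T,\hat S)$.

Let $U=\sigma^{-1}(1)$ and $W=\sigma^{-1}(-1)$, and let $H$ consist of the edges of $G$ between $U$ and $W$. The third rule, with a single mark, shows that every degree in $H$ is $k/2\pm\varepsilon k$.

For $f:V(G)\to\mathbb R$, define
$$\operatorname{cut}(f)=\sum_{uw\in E(H)}|f(u)-f(w)|,$$
$$\operatorname{Err}(f)=\frac k2\big(f(U)-f(W)\big)-\sum_{uw\in E(H)}\big(f(u)-f(w)\big),$$
where $u\in U$ and $w\in W$. The functional $\operatorname{Err}$ is linear, and $|\operatorname{Err}(f)|\le\varepsilon k\|f\|_1$.

**Approximating a pair of sets.** Fix $S\subseteq U$ and $T\subseteq W$. Put $f=1_{S\cup T}$ and $m=|S|+|T|$. There is a code $F$ with $|F|=O(Lm/k)$ such that

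- every vertex in $\hat S$ has at least $k/8$ neighbours in $T$, and every vertex outside $\hat S$ has at most $3k/8$;
- the same holds for $\hat T$ and neighbours in $S$.

To see this, sample $S_0\subseteq S$ and $T_0\subseteq T$ at rate $p$, and use $S_1,T_1$ to correct the vertices that violate these conditions. Only the at most $km$ neighbours of $S\cup T$ can need correction. By a Chernoff bound, each does so with probability at most $k^{-3}$. So the expected size of the code is $O(Lm/k)$.

These conditions imply $|\hat S|+|\hat T|\le8m$. Let $\hat f$ equal $1_{\hat S}$ on $U$ and $1_{\hat T}$ on $W$. A vertex where $\hat f\ne f$ meets at least $k/8-\varepsilon k\ge k/10$ edges counted by $\operatorname{cut}(f)$. Hence
$$\|f-\hat f\|_1\le20\operatorname{cut}(f)/k,\qquad \operatorname{cut}(\hat f)\le21\operatorname{cut}(f).\tag{5}$$

**Estimating the error.** Let $b_\pm=\sum(1_{\hat S}(u)-1_{\hat T}(v))_\pm$, summed over all ordered pairs of adjacent vertices of $G$. By regularity, $b_+-b_-=k(|\hat S|-|\hat T|)$. Put $b=b_++b_-$ and $\xi=\varepsilon b+L^3m/\varepsilon$.

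For the first two rules, $\Omega_F\le(b+8m)/k$. So Lemma 8 gives
$$k\hat f(U)=\tfrac k2|\hat S|+O(\xi),\qquad k\hat f(W)=\tfrac k2|\hat T|+O(\xi),$$
$$\sum_{uw\in E(H)}\big(\hat f(u)-\hat f(w)\big)_\pm=\tfrac14b_\pm+O(\xi).$$
It follows that $\operatorname{Err}(\hat f)=O(\xi)$ and $\operatorname{cut}(\hat f)=b/4+O(\xi)$. For small $\varepsilon$, the second estimate and (5) give $b=O(\operatorname{cut}(f)+L^3m/\varepsilon)$. Using (5) again,
$$|\operatorname{Err}(f)|=O\big(\varepsilon\operatorname{cut}(f)+L^3m/\varepsilon\big).$$
Now fix $\varepsilon$ small enough. Then $|\operatorname{Err}(f)|\le\frac12\operatorname{cut}(f)+Km$ for an integer $K=O(L^3)$. Therefore
$$\tfrac k2(|S|-|T|)\le\tfrac32e_H(S,W\setminus T)+K(|S|+|T|).$$
If $|S|\ge|T|$, halving this inequality gives $(r-K)|S|\le r|T|+e_H(S,W\setminus T)$. If $|S|<|T|$, that conclusion is trivial. The other condition of the bipartite factor theorem follows symmetrically. ∎

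## 5. Proof of Proposition 6

Let $G$ have parts $U,W$. Let $\eta$ be a small absolute constant. **Implicit constants in this section do not depend on $\eta$.** Put $C_0=\eta^{-2}$, $D=k/q$ and $\Lambda=L^4/\eta$. Then
$$\Lambda L/D\le\eta.\tag{6}$$
Again let $p=C_1L/k$, where $C_1$ is a large absolute constant.

### 5.1 Three graphs

Let $X=U\times\mathbb Z_q$ and $Y=W\times\mathbb Z_q$, and call their elements *points*. For $0\le j<q/2$, define a $2k$-regular bipartite graph $\Gamma_0$ on $X\cup Y$ by
$$(u,t)\sim(w,t')\iff uw\in E(G)\ \text{ and }\ t+t'\in\{2j,2j+1\}.$$
We suppress the dependence on $j$, and write $N(x)$ for the neighbourhood of a point $x$ in $\Gamma_0$.

A labelling $a$ selects the points $X^*=\{(u,a(u)):u\in U\}$ and $Y^*=\{(w,a(w)):w\in W\}$. Put
$$\Gamma_1=\Gamma_0[X^*\cup Y],\qquad\Gamma_2=\Gamma_0[X^*\cup Y^*],\qquad N^*(y)=N(y)\cap X^*.$$
The graph $\Gamma_2$ is a copy of the subgraph of $G$ from which $M_j$ must be chosen.

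Set $(n_0,n_1,n_2)=(2kq,2k,2D)$. For a function $f$ on the points of $\Gamma_i$, define
$$\mathcal E_i^\pm(f)=\frac1{n_i}\sum_{xy\in E(\Gamma_i)}\big(f(x)-f(y)\big)_\pm,\qquad\mathcal E_i=\mathcal E_i^++\mathcal E_i^-,$$
where $x\in X$ and $y\in Y$. Define also the linear functional
$$\operatorname{Err}(f)=f(X^*)-f(Y^*)-\mathcal E_2^+(f)+\mathcal E_2^-(f).$$
We will show that $\operatorname{Err}$ is too small for Hall's condition to fail.

### 5.2 A short list of subsamples

For each $\delta\in\{2k,2D\}$, there is a list $\mathcal R_\delta$ of $O(k^6)$ sets of points such that a uniformly random member $R$ has the following properties.

**(R1)** Each point lies in $R$ with probability $O(1/\delta)$. Whether $(v,t)\in R$ depends only on $v$ and the parity of $t$.

**(R2)** Let $N$ be a subset of a neighbourhood in $\Gamma_0$, with $\delta/2\le|N|\le2\delta$. For every partition $N=N_0\cup N_1$,
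$$\Pr(R\text{ meets both }N_0\text{ and }N_1)=\Theta\big(\min(|N_0|,|N_1|)/\delta\big).$$

To construct the list, colour $V(G)$ with $k^2$ colours so that vertices with a common neighbour get different colours. Colour $(v,t)$ by the colour of $v$ together with the parity of $t$. The points in any neighbourhood of $\Gamma_0$ then have distinct colours.

Identify these colours with distinct elements of $\mathbb F_P$, for a prime $2k^2\le P\le4k^2$. Fix a set of $\lceil P/(8\delta)\rceil$ residues. For each polynomial over $\mathbb F_P$ of degree at most two, let $R$ consist of the points whose colour it maps into this set.

Each point lies in $R$ with the same probability $\theta\in[1/(8\delta),1/(4\delta)]$, which gives (R1). These events are 3-wise independent on $N$. The probability in (R2) is at most $|N_0||N_1|\theta^2$. For $z_0\in N_0$ and $z_1\in N_1$, the event $R\cap N=\{z_0,z_1\}$ has probability at least $\theta^2(1-|N|\theta)\ge\theta^2/2$. These events are disjoint, so (R2) follows.

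### 5.3 Choosing the labels

A code $F$ now specifies a set of *jumps* in $Y$, a set of *first corrections* in $X$, and a set of *second corrections* in $X$. This needs $O(q)$ symbols. For each $j$, a code determines three $\{0,1\}$-valued functions.

- The function $\gamma_F$ is defined on $Y$. For $0\le i<q$, the value $\gamma_F(w,j+i)$ is the parity of the number of jumps among $(w,j),\dots,(w,j+i)$.
- The function $\hat f_F$ is defined on $X\cup Y$. At $x\in X$, take the indicator of $\gamma_F(N(x))\ge pk$, and flip it if $x$ is a first correction. At $y\in Y$, take the majority value of $\hat f_F$ on $N(y)$, with ties resolved as $0$.
- The function $\tilde f_F$ is defined on $X$. It is obtained from $\hat f_F$ by flipping the values at the second corrections.

All three are local rules.

Apply Lemma 9 to label $U$, using the following rules for every $j$. The first two vanish on $Y$.

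**(U1)** For each $R\in\mathcal R_{2k}$: $\varphi_F(x)$ indicates that $\gamma_F$ takes both values on $N(x)\cap R$.

**(U2)** $\varphi_F(x)=\frac1{2k}\sum_{y\in N(x)}(\hat f_F(x)-\hat f_F(y))_\pm$.

**(U3)** $\varphi_F(u,t)=\hat f_F(u,t)$ and $\varphi_F(w,t)=\hat f_F(w,2j-t)$.

This fixes $X^*$, and $|N^*(y)|=(1\pm\eta)2D$ for every $y\in Y$.

Next apply Lemma 9 with the two sides exchanged to label $W$. Use the following rules for every $j$. They may depend on $X^*$, which is now fixed. The first two vanish on $X$.

**(W1)** For each $R\in\mathcal R_{2D}$: $\varphi_F(y)$ indicates that $\tilde f_F$ takes both values on $N^*(y)\cap R$.

**(W2)** $\varphi_F(y)=\frac1{4D}\sum_{x\in N^*(y)}(\hat f_F(x)-\hat f_F(y))_\pm$.

**(W3)** $\varphi_F(w,t)=\hat f_F(w,t)$ and $\varphi_F(u,t)=\hat f_F(u,2j-t)$.

The labelling is now complete. Fix $j$ for the rest of the proof. All degrees in $\Gamma_2$ are $(1\pm\eta)2D$, so every function $f$ satisfies
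$$|\operatorname{Err}(f)|\le\eta\sum_{z\in X^*\cup Y^*}|f(z)|.\tag{7}$$

For coded functions there is a sharper estimate. Write $\hat f=\hat f_F$ and $\xi=\eta\,\mathcal E_0(\hat f)+\Lambda|F|$. Rule (U2) gives $\mathcal E_1^\pm(\hat f)=\mathcal E_0^\pm(\hat f)+O(\xi)$. Rule (W2) compares $\mathcal E_2^\pm(\hat f)$ with $\mathcal E_1^\pm(\hat f)$ in the same way. Thus
$$\mathcal E_2^\pm(\hat f)=\mathcal E_0^\pm(\hat f)+O(\xi).\tag{8}$$

For $uw\in E(G)$, both $(u,t)$ and $(u,t+1)$ are adjacent to $(w,2j-t)$. So rule (U3) has $\mu(\nabla\varphi_F)\le4\mathcal E_0(\hat f)$, and the same holds for (W3). Hence
$$\hat f(X^*)=\hat f(X)/q+O(\xi),\qquad\hat f(Y^*)=\hat f(Y)/q+O(\xi).$$
Since $\Gamma_0$ is $2k$-regular, $(\hat f(X)-\hat f(Y))/q=\mathcal E_0^+(\hat f)-\mathcal E_0^-(\hat f)$. Combining these facts gives, for every code $F$,
$$|\operatorname{Err}(\hat f_F)|=O\big(\eta\,\mathcal E_0(\hat f_F)+\Lambda|F|\big).\tag{9}$$

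### 5.4 Every set is close to a coded set

**Lemma 10.** *Let $f:X^*\cup Y^*\to\{0,1\}$. Let $\zeta$ be the number of points $(u,j)\in X^*$ where $f=1$, and put $A_2=\mathcal E_2(f)+\zeta$. Then there is a code $F$ such that*
$$|F|=O(LA_2/D),\qquad\mathcal E_0(\hat f_F)=O(A_2),$$
*and $\hat f_F$ differs from $f$ at $O(A_2)$ points of $X^*\cup Y^*$.*

*Proof.* For every $y\in Y$, let $g(y)$ be a majority value of $f$ on $N^*(y)$, and put
$$m^*(y)=\frac1{2D}\big|\{x\in N^*(y):f(x)\ne g(y)\}\big|.$$
For every $x\in X$, let $\bar g(x)$ be the average of $g$ on $N(x)$, and put $m(x)=\min(\bar g(x),1-\bar g(x))$. Define
$$A_1=\frac{m^*(Y)}q+\zeta,\qquad A_0=\frac{m(X)}q+\frac1q\sum_{w\in W}g(w,j).$$
Counting edges of $\Gamma_1$ from both ends gives
$$\frac{m^*(Y)}q=\frac1{2k}\sum_{xy\in E(\Gamma_1)}|f(x)-g(y)|=\sum_{x\in X^*}|f(x)-\bar g(x)|\ \ge\ m(X^*).\tag{10}$$
Also $m^*(Y^*)\le\mathcal E_2(f)$, because $g(y)$ is a majority value.

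*Step 1: the cost of recording $g$.* For $w\in W$, put
$$J(w)=g(w,j)+\sum_{t\in\mathbb Z_q}|g(w,t+1)-g(w,t)|.$$
With at most $J(w)$ jumps we can *record* $w$, that is, arrange that $\gamma_F(w,\cdot)=g(w,\cdot)$.

The neighbourhood of each $x\in X$ consists of $k$ pairs of the form $\{(w,t),(w,t+1)\}$. At most $2k\,m(x)$ of these pairs carry both values of $g$. Each such pair lies in $k$ neighbourhoods. Hence $J(W)\le2qA_0$, that is,
$$J(W)/k\le2A_0/D.\tag{11}$$

*Step 2: $A_0=O(A_1)$.* For $R\in\mathcal R_{2k}$, let the code $F_R$ record every $w$ for which $R$ contains a point $(w,t)$. Then $\gamma_{F_R}=g$ on $R\cap Y$. By (R1) and (11), the average size of $F_R$ is $O(A_0/D)$.

Apply the guarantee for rule (U1), with this $R$, to the code $F_R$. It gives
$$(1-3\eta)\,\varphi_{F_R}(X)/q\le\varphi_{F_R}(X^*)+O(\Lambda|F_R|).$$
By (R2), the average of $\varphi_{F_R}(x)$ over $R$ is $\Theta(m(x))$. Averaging, and using (6) and (10), we obtain
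$$m(X)/q=O\big(m(X^*)+\Lambda A_0/D\big)=O(A_1+\eta A_0).$$

Each point $y=(w,j)$ has at least $D/2$ neighbours $x=(u,j)$ in $X^*$. Sum the inequality $g(y)\le f(x)+|f(x)-g(y)|$ over these edges. By (10),
$$\frac D2\sum_wg(w,j)\le k\zeta+2k\,\frac{m^*(Y)}q\le2kA_1.$$
Thus $A_0=O(A_1+\eta A_0)$. Since $\eta$ is small, $A_0=O(A_1)$.

*Step 3: the code.* Record each $w\in W$ independently with probability $p$. Then add the first corrections needed to ensure
$$|\hat f_F(x)-\bar g(x)|\le2/3\qquad\text{for all }x\in X.\tag{12}$$
The quantity $\gamma_F(N(x))$ is a sum of independent variables in $[0,2]$, with mean $2pk\,\bar g(x)$. A correction at $x$ is needed only if it deviates from this mean by at least $pk/3$. By a Chernoff bound, this has probability at most $k^{-3}$.

Moreover, only points with $\bar g(x)>0$ can need correction, and there are at most $kq\,J(W)\le k^2J(W)$ of them. The expected size of the code is therefore at most $(p+1/k)J(W)$. By (11) and Step 2, we can fix $F$ satisfying (12) with
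$$|F|=O(LA_1/D).\tag{13}$$

By (12), $|\hat f_F(x)-\bar g(x)|\le2m(x)$ for all $x$. Given the values of $\hat f_F$ on $X$, its majority values on $Y$ make $\mathcal E_0$ no larger than the values of $g$ would. So
$$\mathcal E_0(\hat f_F)\le2m(X)/q=O(A_1).\tag{14}$$
Let $B=\{x\in X^*:f(x)\ne\hat f_F(x)\}$. By (12), $|f(x)-\bar g(x)|\ge1/3$ on $B$. So (10) gives
$$|B|\le3A_1.\tag{15}$$

*Step 4: $A_1=O(A_2)$.* For $R\in\mathcal R_{2D}$, form $F'_R$ from $F$ by adding second corrections at the points of $B\cap R$. Then $\tilde f_{F'_R}=f$ on $X^*\cap R$. By (R1), (13) and (15), the average size of $F'_R$ is $O(LA_1/D)$.

Apply the guarantee for rule (W1), with this $R$, to the code $F'_R$. By (R2), the average of $\varphi_{F'_R}(y)$ over $R$ is $\Theta(m^*(y))$. Averaging as in Step 2 gives
$$m^*(Y)/q=O\big(m^*(Y^*)+\Lambda LA_1/D\big)=O\big(\mathcal E_2(f)+\eta A_1\big).$$
Adding $\zeta$, and using that $\eta$ is small, gives $A_1=O(A_2)$.

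*Step 5: the errors on $Y^*$.* By Step 4 and (13)–(15), it remains only to bound the size of $B'=\{y\in Y^*:f(y)\ne\hat f_F(y)\}$. By (6) and (8), $\mathcal E_2(\hat f_F)=O(A_2)$.

Every edge $xy$ of $\Gamma_2$ with $y\in B'$ satisfies $f(x)\ne f(y)$, or $\hat f_F(x)\ne\hat f_F(y)$, or $x\in B$. All degrees of $\Gamma_2$ lie between $D$ and $4D$. Hence
$$D|B'|\le2D\,\mathcal E_2(f)+2D\,\mathcal E_2(\hat f_F)+4D|B|,$$
and so $|B'|=O(A_2)$. ∎

### 5.5 Hall's condition

Let $f:X^*\cup Y^*\to\{0,1\}$, and take $F$ from Lemma 10. Apply (7) to $f-\hat f_F$ and (9) to $\hat f_F$. By (6),
$$|\operatorname{Err}(f)|=O(\eta)\,\big(\mathcal E_2(f)+\zeta\big).$$
We fix $\eta$ small enough that
$$|\operatorname{Err}(f)|\le\tfrac15\big(\mathcal E_2(f)+\zeta\big).\tag{16}$$

Let $S\subseteq X^*$ contain no point with label $j$. Let $T$ be its neighbourhood in $\Gamma_2$, and put $f=1_{S\cup T}$. Then $\zeta=0$ and $\mathcal E_2^+(f)=0$. By (16),
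$$|S|-|T|=\operatorname{Err}(f)-\mathcal E_2(f)\le0.$$

Now let $T\subseteq Y^*$ contain no point with label $j$. Let $S$ be its neighbourhood in $\Gamma_2$, and put $f=1_{S\cup T}$. Then $\mathcal E_2^-(f)=0$. Each point of $S$ with label $j$ has at least $D/2$ neighbours in $Y^*$ with label $j$, and $f$ vanishes on them. So $\zeta\le4\mathcal E_2(f)$, and (16) gives
$$|S|-|T|=\operatorname{Err}(f)+\mathcal E_2(f)\ge0.$$

By Hall's theorem and the Mendelsohn–Dulmage theorem, $\Gamma_2$ has a matching covering every point of $X^*\cup Y^*$ whose label is not $j$. Let $M_j$ be the corresponding matching of $G$. The same labelling works for every $j$, so $M_0,\dots,M_{q/2-1}$ form the required block. ∎

This completes the proofs of Theorems 1, 2 and 3.

## 6. What remains open

We have not proved either conjecture exactly. By Lemma 4, a version of Theorem 3 with $O(1)$ blocks of total length $\Delta+O(1)$ would prove both up to an additive constant.

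For linear arboricity, the bound of [6] remains stronger than Theorem 2 when $\log n=o(\log^6\Delta)$. Our argument also does not cover *list* linear arboricity, for which Lang and Postle [13] proved the error term $O(\Delta^{1/2}\log^4\Delta)$.

## References

1. J. Akiyama, G. Exoo, F. Harary, Covering and packing in graphs III: cyclic and acyclic invariants, *Math. Slovaca* 30 (1980).
2. N. Alon, The linear arboricity of graphs, *Israel J. Math.* 62 (1988).
3. N. Alon, J. Spencer, *The Probabilistic Method*, 4th ed., Wiley, 2016.
4. N. Alon, M. Tarsi, Colorings and orientations of graphs, *Combinatorica* 12 (1992).
5. Y. Bilu, N. Linial, Lifts, discrepancy and nearly optimal spectral gap, *Combinatorica* 26 (2006).
6. M. Christoph, N. Draganić, A. Girão, E. Hurley, L. Michel, A. Müyesser, New bounds for linear arboricity and related problems, arXiv:2507.20500.
7. A. Ferber, J. Fox, V. Jain, Towards the linear arboricity conjecture, *J. Combin. Theory Ser. B* 142 (2020).
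8. F. Galvin, The list chromatic index of a bipartite multigraph, *J. Combin. Theory Ser. B* 63 (1995).
9. R. Häggkvist, J. Janssen, New bounds on the list-chromatic index of the complete graph and other simple graphs, *Combin. Probab. Comput.* 6 (1997).
10. J. Janssen, The Dinitz problem solved for rectangles, *Bull. Amer. Math. Soc.* 29 (1993).
11. J. Kahn, Asymptotically good list-colorings, *J. Combin. Theory Ser. A* 73 (1996).
12. D. Karger, Random sampling in cut, flow, and network design problems, *Math. Oper. Res.* 24 (1999).
13. R. Lang, L. Postle, An improved bound for the linear arboricity conjecture, arXiv:2008.04251.
14. J. Matoušek, E. Welzl, L. Wernisch, Discrepancy and approximations for bounded VC-dimension, *Combinatorica* 13 (1993).
15. M. Molloy, An improved bound for the List Colouring Conjecture, seminar abstract, UC San Diego, 2024.
16. M. Molloy, B. Reed, Near-optimal list colorings, *Random Structures Algorithms* 17 (2000).
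17. J. A. Noel, The List Total Colouring Conjecture is false, arXiv:2609.38417.
18. A. A. Sapozhenko, On the number of connected subsets with given cardinality of the boundary in bipartite graphs, *Metody Diskret. Analiz.* 45 (1987).
19. U. Schauz, Flexible color lists in Alon and Tarsi's theorem, and time scheduling with unreliable participants, *Electron. J. Combin.* 17 (2010), R13.
20. A. Schrijver, *Combinatorial Optimization: Polyhedra and Efficiency*, Springer, 2003.
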